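\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\title{The topology of Runge domains in $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{criterion}[theorem]{Criterion}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\fW}{\mathfrak{W}}

\begin{document}

\begin{abstract}
We show that $\C^2$ contains a Runge domain which is an exotic $\R^4$,
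and a contractible Runge domain which is not homeomorphic to $\R^4$.
We also determine the homotopy types of polynomially convex domains in
$\C^2$ up to wedge sum with circles: they are those of the exteriors of
ribbon discs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Runge domains and polynomial convexity}
The {\em polynomial hull} of a compact set $K\subset\C^n$ is
$$
  \widehat K:=\{z\in\C^n \mid |P(z)|\le\max_K|P|
  \text{ for all polynomials }P\},
$$
and $K$ is {\em polynomially convex} if $\widehat K=K$. A connected open
set $U\subset\C^n$ is a {\em Runge domain} if $\widehat K\subset U$ for
every compact $K\subset U$. Equivalently, $U$ is a domain of holomorphy
on which every holomorphic function is a locally uniform limit of
polynomials.

Following~\cite{CE12}, we use the term {\em $i$-convex} for smooth
strictly plurisubharmonic functions. A {\em polynomially convex domain}
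will mean a compact connected polynomially convex submanifold
$W\subset\C^n$ of codimension zero with smooth strictly pseudoconvex
boundary. The interior of such a domain is a Runge domain, and every
Runge domain is exhausted by polynomially convex domains.

By theorems of J.-P.~Serre~\cite{Ser55} and of A.~Andreotti and
R.~Narasimhan~\cite{AN62}, a Runge domain $U\subset\C^n$ satisfies
\begin{equation}\label{eq:AN}
  H_k(U)=0\ \text{ for }k\ge n,\qquad H_{n-1}(U)\text{ is torsion free}.
\end{equation}
For $n\ge3$, K.~Cieliebak and Y.~Eliashberg~\cite{CE15} proved a
converse: a compact domain in $\C^n$ which is built from handles of index
$\le n$ and satisfies~\eqref{eq:AN} is isotopic to a polynomially convex
one. This paper is about the case $n=2$, where their $h$-principles are
not available.

\subsection{Topology of simply connected Runge domains}
A Runge domain in $\C$ is diffeomorphic to $\R^2$. For $n\ge3$, a
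contractible Runge domain in $\C^n$ is simply connected at infinity,
because its handles have codimension $\ge3$, so it is diffeomorphic to
$\R^{2n}$ by a theorem of J.~Stallings~\cite{Sta62}. In $\C^2$, every
simply connected Runge domain is contractible by~\eqref{eq:AN}, and
every simply connected polynomially convex domain is diffeomorphic to
the ball (see Remark~\ref{rem:ball}). This leaves the following question.

\smallskip
{\em Is every simply connected Runge domain in $\C^2$ diffeomorphic, or
at least homeomorphic, to $\R^4$?}
\smallskip

Our first two results answer it in both categories.

\begin{theorem}\label{thm:exotic}
There exists a bounded Runge domain in $\C^2$ which is homeomorphic, but
not diffeomorphic, to $\R^4$.
\end{theorem}

\begin{theorem}\label{thm:wild}
There exists a bounded contractible Runge domain in $\C^2$ which is not
simply connected at infinity, and hence not homeomorphic to $\R^4$.
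\end{theorem}

The closest earlier results are due to
R.~Gompf~\cite{Gom98,Gom05,Gom13,Gom20}. He constructed domains of
holomorphy in $\C^2$ which are exotic $\R^4$'s, as well as compact
contractible strictly pseudoconvex domains in $\C^2$ with non-simply
connected boundary. The latter are never polynomially convex, by
Remark~\ref{rem:ball}. To our knowledge, no Runge example of either kind
was known. For rationally convex domains in $\C^2$ see~\cite{NS16}.

\subsection{Topology of polynomially convex domains}
Let $\Delta\subset B^4$ be a finite union of disjoint properly embedded
smooth discs. It is called {\em ribbon} if, after an isotopy, the radius
function restricts to a Morse function on $\Delta$ without interior local
maxima. We call the complement of an open tubular neighborhood of
$\Delta$ a {\em ribbon exterior}. Up to homotopy equivalence, the ribbon
exteriors are the $2$-complexes of the presentations
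\begin{equation}\label{eq:pres}
 \langle x_1,\dots,x_b,y_1,\dots,y_q \mid
 y_i=w_i\,x_{j(i)}\,w_i^{-1},\ i=1,\dots,q\rangle,
\end{equation}
where the $w_i$ are arbitrary words in all the generators;
see~\cite{How85} and Section~\ref{sec:ribbon}.

\begin{theorem}\label{thm:ribbon}
(a) For every polynomially convex domain $W\subset\C^2$ there is a
$k\ge0$ such that the boundary connected sum
$W\natural\,k(S^1\times B^3)$ is diffeomorphic to a ribbon exterior.

(b) Every ribbon exterior is homotopy equivalent to a polynomially convex
domain in $\C^2$.

(c) The interior of every ribbon exterior is homeomorphic to a bounded
Runge domain in $\C^2$.
\end{theorem}

By~\cite[Theorem A]{NRS26}, part (a) also constrains connected
polynomially convex sets which merely have $C^1$ boundary. Parts (a) and
(b) together give

\begin{cor}\label{cor:homotopy}
For a finite connected complex $K$ the following are equivalent:
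\begin{enumerate}
\item the wedge sum of $K$ with some finite number of circles is homotopy
equivalent to a polynomially convex domain in $\C^2$;
\item the wedge sum of $K$ with some finite number of circles is homotopy
equivalent to the $2$-complex of a presentation~\eqref{eq:pres}. \qed
\end{enumerate}
\end{cor}

The product of the exterior of a knot $K\subset S^3$ with an interval is
the exterior of the usual ribbon disc for $K\#(-K)$. So part (c) yields

\begin{cor}
For every knot $K\subset S^3$, the manifold $(S^3\setminus K)\times\R$ is
homeomorphic to a Runge domain in $\C^2$. \qed
\end{cor}

Whether ribbon exteriors are aspherical is a well-known special case of
Whitehead's asphericity question~\cite{How85}. Asphericity passes to
increasing unions and is unaffected by wedge sum with circles, so we
obtain

\begin{cor}
All Runge domains in $\C^2$ are aspherical if and only if all ribbon
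exteriors are aspherical. \qed
\end{cor}

For exteriors of regular {\em Lagrangian} discs, a polynomially convex
realization can be obtained by combining~\cite{CE15} with the work of
J.~Conway, J.~Etnyre and B.~Tosun~\cite{CET21}. The boundary of such a
disc must have Thurston--Bennequin invariant $-1$~\cite{Cha10}, which
excludes many ribbon knots. Theorem~\ref{thm:ribbon} has no hypothesis of
this kind. On the other hand, we do not know whether one can always take
$k=0$ in (a), and we make no claim about diffeomorphism types in (b) and
(c).

\subsection{Symplectic topology of Runge domains}
Our starting point is the idea of~\cite{CE15} that a domain can be made
polynomially convex once a Weinstein structure on it has been extended to
one homotopic to the standard structure on $\C^n$. We will apply it
infinitely many times, so we have to keep track of the extensions.

A {\em Weinstein cobordism} is a compact cobordism $C$ from $\p_-C$ to
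$\p_+C$ with a symplectic form $\om$, a Morse function $\phi$ having
$\p_\pm C$ as its extremal regular level sets, and a Liouville field $X$
which is gradient-like for $\phi$. It is a {\em Weinstein domain} if
$\p_-C=\emptyset$. In a {\em Weinstein homotopy}, births and deaths of
critical points are allowed. Regular level sets of $\phi$ carry contact
structures, and we write $A\cup C$ for the composition of two Weinstein
cobordisms with $\p_+A=\p_-C$. An $i$-convex Morse function $\psi$ on a
cobordism in $\C^2$, with $\p_\pm C$ as extremal regular level sets,
induces a Weinstein structure $\fW(\psi)$. See~\cite{CE12} for these
notions.

Let $C$ and $C'$ be Weinstein cobordisms whose negative boundary is the
same contact manifold $Y$. We write $C\sim C'$ if, under a diffeomorphism
$C\to C'$ equal to the identity on $Y$, they are joined by a Weinstein
homotopy which induces a constant contact structure on $Y$.

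\begin{theorem}\label{thm:Weinstein}
Let $V_0\subset V_1\subset\cdots$ be connected $4$-dimensional Weinstein
domains such that $V_{k+1}=V_k\cup A_k$ for Weinstein cobordisms $A_k$.
Suppose that there are Weinstein cobordisms $C_k$ with $\p_-C_k=\p V_k$
such that
\begin{itemize}
\item[(C1)] $V_0\cup C_0$ is diffeomorphic to $B^4$;
\item[(C2)] $C_k\sim A_k\cup C_{k+1}$ for all $k\ge0$.
\end{itemize}
Then there is a smooth embedding $f$ of $\bigcup_kV_k$ into the unit ball
of $\C^2$ such that each $f(V_k)$ is a polynomially convex domain. In
particular, the image of $f$ is a Runge domain.
\end{theorem}

For Theorem~\ref{thm:wild} we produce such a sequence by handle slides.
Each step kills the fundamental group of $V_k$, while it enlarges that of
$V_k\setminus\Int V_0$ by an HNN extension. For
Theorems~\ref{thm:exotic} and~\ref{thm:ribbon}(c) the $A_k$ are the stages
of Casson handles, made Weinstein as in~\cite{Gom98}, and the main point
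is to verify (C2). For this we use a trace of flexibility which survives
in dimension four: a $2$-handle which cancels a $1$-handle can be knotted
and reframed without changing the Weinstein homotopy class
(Lemma~\ref{lem:exchange}).

\section{Topological preliminaries}\label{sec:top}

All manifolds are oriented. Our reference for handle calculus
is~\cite{GS99}.

\subsection{Ribbon discs}\label{sec:ribbon}
Let $Z$ be a compact $4$-manifold. We call a $q$-component link in $\p Z$
{\em standard} if some diffeomorphism $Z\cong\natural\,q(S^1\times B^3)$
takes it to a union of circles $S^1\times\{\mathrm{pt}\}$, one in each
summand. Attaching $2$-handles along a standard link, with any framings,
gives $B^4$.

\begin{lemma}\label{lem:ribbon}
Let $R$ be a ribbon exterior. Then there are a Weinstein domain
$V\cong\natural\,m(S^1\times B^3)$, a Legendrian link $L\subset\p V$, and
a framed link $\Gamma\subset\p V\setminus L$ such that
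\begin{enumerate}
\item $R$ is obtained from $V$ by attaching $2$-handles along $\Gamma$;
\item $\Gamma$ is a standard link in the boundary of the domain obtained
from $V$ by attaching Weinstein $2$-handles along $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each ribbon disc consists of discs, corresponding to the minima, which
are joined by bands in the pattern of a tree. Choose a root in each tree.
After sliding the ends of the bands, we may assume that each disc which
is not a root meets exactly one band, and that this band joins it to a
root.

By~\cite[Section 6.2]{GS99}, $R$ has a Kirby diagram with a dotted circle
for each minimum and a $0$-framed circle $\Gamma_i$ for each band. The
$\Gamma_i$ bound disjoint thin discs which follow the cores of the bands.
The $i$-th of these meets the dotted link in two points, one at each end
of the band. This diagram gives the presentation~\eqref{eq:pres}. Let $V$
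be the $1$-handlebody of the dotted link, let $\Gamma=\bigcup\Gamma_i$,
and let $L$ consist of small $0$-framed meridians of the root circles.
Attaching $2$-handles along $L$ erases the root circles. The thin discs
then show that the $\Gamma_i$ are meridians of the remaining dotted
circles, so $\Gamma$ has become standard.

Finally, each component of $L$ is a circle $S^1\times\{\mathrm{pt}\}$ in
its own summand of $V$. Any two framings of this circle are related by a
diffeomorphism of $S^1\times B^3$ which rotates the second factor. So we
can identify $V$ with the standard Weinstein $1$-handlebody in such a way
that $L$ is Legendrian and its framing is that of the Weinstein handles.
\end{proof}

The next lemma is a version for disc links of an observation of T.~Abe
and M.~Tange~\cite{AT16}.

\begin{lemma}\label{lem:cocores}
Suppose that a handle decomposition of $B^4$ is obtained from a single
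$0$-handle by isotopies, handle slides, and creations and cancellations of
pairs of indices $(0,1)$ and $(1,2)$. Then the union of the cocores of its
$2$-handles is ribbon.
\end{lemma}

\begin{proof}
We follow the union of the cocores through the moves. Creating a pair of
indices $(1,2)$ adds a split trivial disc, and cancelling such a pair
deletes a disc. Sliding a $2$-handle $h$ over a $2$-handle $h'$ is, upside
down, a slide of the dual of $h'$ over the dual of $h$. It therefore
replaces the cocore of $h'$ by its sum with a parallel copy of the cocore
of $h$, taken along a band in $\p B^4$. The remaining moves act by
isotopies. A close parallel copy of a disc without local maxima has no
local maxima, and a band contributes only a saddle. So the union stays
ribbon.
\end{proof}

\subsection{Casson handles}\label{sec:Casson}
Let $M=S^1\times B^3$ and $\tau=S^1\times\{\mathrm{pt}\}\subset\p M$. The
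exterior $N$ of $\tau$ in $\p M$ is a solid torus, whose core we denote
by $\sigma$. A longitude $\ell\subset\p N$ frames both $\sigma$ and
$\tau$. Let $P_\ell\subset N$ be the Whitehead double of $\sigma$ along
the framing $\ell$, with a positive clasp. We frame $P_\ell$ by a Seifert
surface in $N$. Meridional twists of $N$ extend over $M$, so up to
diffeomorphism the framed link $P_\ell\cup(\tau,\ell)$ in $\p M$ does not
depend on $\ell$.

Let $K$ be a framed knot in the boundary of a $4$-manifold $V$. To attach
a {\em kinky handle with $n$ positive kinks} along $K$ means to form
$V\natural\,nM$ and to attach a $2$-handle along the framed connected sum
$K\#\,nP_\ell$; see~\cite[Section 6.1]{GS99}. We call the $n$ copies of
$(\tau,\ell)$ its {\em tips}. Attaching kinky handles along all tips, then
along all of their tips, and so on, produces a {\em Casson handle}. We
only use positive kinks.

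By a theorem of M.~Freedman~\cite{Fre82}, every Casson handle is
homeomorphic to an open $2$-handle relative to its framed attaching
region. Hence {\em the interior of $V$ with Casson handles attached along
a framed link is homeomorphic to the interior of $V$ with $2$-handles
attached along the same link.}

\section{Complex analytic and symplectic preliminaries}\label{sec:sympl}

\subsection{Criteria for polynomial convexity}
We use the classical criterion of K.~Oka in the following form;
see~\cite[Section 1.3]{Sto07}, and~\cite[Section 3.1]{CE15} for the
normalization at infinity.

\begin{criterion}\label{crit:Oka}
A compact sublevel set of a continuous plurisubharmonic function on
$\C^2$ is polynomially convex. Conversely, a polynomially convex domain
is a regular sublevel set of an $i$-convex function on $\C^2$ which is a
positive multiple of $|z|^2$ outside a compact set.
\end{criterion}

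\begin{remark}\label{rem:ball}
The following consequence of known results was quoted in the
introduction. Let $W\subset\C^2$ be a polynomially convex domain with
$H_1(W)=0$. Then $W$ is acyclic by~\eqref{eq:AN}. By
Criterion~\ref{crit:Oka}, its complement $E$ in a large ball is a homology
cobordism from $\p W$ to $S^3$ with handles of index $\le2$. For such a
cobordism $\pi_1(\p W)\to\pi_1(E)$ is injective and
$\pi_1(S^3)\to\pi_1(E)$ is surjective, by an argument of C.~Gordon
(see~\cite{DLVW22}). So $\p W\cong S^3$ by the Poincar\'e conjecture, and
$W\cong B^4$ by Theorem~\ref{thm:CE}(b) below.
\end{remark}

From now on $B\subset\C^2$ denotes the closed unit ball.

\begin{lemma}\label{lem:sublevel}
Let $D\subset\Int B$ be a smoothly bounded compact domain, possibly empty.
Let $\psi$ be an $i$-convex function on $B\setminus\Int D$ which equals
its minimum on $\p D$ and its maximum on $\p B$. Then $D\cup\{\psi\le c\}$
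is polynomially convex for $\min\psi<c<\max\psi$.
\end{lemma}

\begin{proof}
Define $u:=c$ on $D$, $u:=\max(\psi,c)$ on $B\setminus D$, and
$u:=\max\psi+a(|z|^2-1)$ outside $B$. For large $a$, near $\p B$ the
function $u$ is the maximum of the last expression and an $i$-convex
extension of $\psi$. So $u$ is continuous and plurisubharmonic on $\C^2$,
and Criterion~\ref{crit:Oka} applies to $\{u\le c\}$.
\end{proof}

The passage from Weinstein structures to $i$-convex functions is provided
by the following results, which hold in complex dimension two.

\begin{theorem}[{\cite[Theorems 15.1 and 16.6]{CE12}}]\label{thm:CE}
(a) Let $C\subset\C^2$ be a cobordism, and let $(\om_t,X_t,\phi_t)$,
$t\in[0,1]$, be a Weinstein homotopy on $C$ which is constant near $\p_-C$
and starts at $\fW(\phi_0)$ for an $i$-convex function $\phi_0$. Then,
after composing $\phi_1$ with an increasing diffeomorphism of $\R$, there
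is a diffeomorphism $h$ of $C$, equal to the identity on $\p_-C$, such that
$\psi:=\phi_1\circ h^{-1}$ is $i$-convex and $h^*\fW(\psi)$ is homotopic to
$(\om_1,X_1,\phi_1)$ with fixed function $\phi_1$.

(b) Every Weinstein domain with boundary $S^3$ is, up to diffeomorphism,
Weinstein homotopic to $(B,\fW(|z|^2))$.
\end{theorem}

In (a) it suffices that the homotopy induces a constant contact structure
on $\p_-C$. Indeed, we can then multiply the Liouville forms by positive
constants, depending on $t$, and insert a piece of the symplectization of
$\p_-C$ to make the homotopy constant near $\p_-C$. This changes the final
structure only by a rescaling and a trivial collar.

\subsection{Moving Weinstein handles}
For a Legendrian link $\Lambda$ in a closed contact $3$-manifold $Y$, let
$H(\Lambda)$ be the Weinstein cobordism obtained from $[0,1]\times Y$ by
attaching $2$-handles along $\Lambda$. Their framing, the {\em Weinstein
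framing}, is the contact framing minus one. We use the following standard
facts~\cite[Chapter 12]{CE12}.
\begin{itemize}
\item[(H1)] Up to $\sim$, the cobordism $H(\Lambda)$ depends only on the
Legendrian isotopy class of $\Lambda$, and handles with disjoint attaching
spheres can be attached in any order.
\item[(H2)] A $1$-handle, followed by a $2$-handle whose attaching circle
meets the belt sphere of the $1$-handle transversely in one point, is
equivalent under $\sim$ to the trivial cobordism.
\end{itemize}

Legendrian handle slides are described in~\cite{DG09}. We need to perform
them along a prescribed path and with a prescribed sign.

\begin{lemma}\label{lem:slide}
Let $\Lambda,\Lambda^*$ be disjoint oriented Legendrian knots in a
connected contact manifold $Y$, freely homotopic to
$\lambda,\mu\in\pi_1(Y)$. For each $g\in\pi_1(Y)$ and each choice of sign
there is a Legendrian knot $\Lambda'\subset Y\setminus\Lambda^*$, freely
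homotopic to $\lambda\,g\mu^{\pm1}g^{-1}$, such that
$H(\Lambda\sqcup\Lambda^*)\sim H(\Lambda'\sqcup\Lambda^*)$.
\end{lemma}

\begin{proof}
Let $Y'=\p_+H(\Lambda^*)$, and let $S\subset Y'$ be the belt circle, which
is Legendrian. The Liouville flow identifies $Y\setminus\Lambda^*$ with
$Y'\setminus S$, and a meridian of $S$ corresponds to a longitude of
$\Lambda^*$. The map $\pi_1(Y\setminus\Lambda^*)\to\pi_1(Y)$ is onto. So by
(H1) it suffices to find a Legendrian isotopy of $\Lambda$ in $Y'$ which
crosses $S$ exactly once, with a given sign, along a given homotopy class
of paths from $\Lambda$ to $S$.

Represent this class by an embedded positively transverse arc which meets
$\Lambda\cup S$ only at its ends. Choose a contact form for which the arc
is a nondegenerate Reeb chord. In a flow box, $\Lambda$ and $S$ project to
two transverse curves in a symplectic disc, which we take as coordinate
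axes. This gives a cylinder
$$
 Q=\{(re^{i\theta},z)\mid r\le\eps,\ -\eps\le z\le T+\eps\}
$$
with contact form $dz+r^2d\theta$, which meets $\Lambda$ in the real
diameter at height $0$, and $S$ in the imaginary diameter at height $T$.

Let $v:[0,\eps]\to[0,T]$ be a smooth nonincreasing function which equals
$T$ near $0$ and $0$ near $\eps$, and set
$a(r):=\int_r^\eps v'(\rho)\rho^{-2}d\rho$. Since $v'+r^2a'=0$, the arcs
$$
 s\mapsto\bigl(s\,e^{i\,t\,a(|s|)},\ t\,v(|s|)\bigr),\qquad |s|\le\eps,
$$
define a Legendrian isotopy of $\Lambda$ with parameter $t$. By varying
$v$ we can arrange $a(0)=-m\pi$ for any sufficiently large integer $m$. At
time $t=1$ the part of the arc at height $T$ is then a segment of the real
axis. If we stop shortly after $t=1$, the isotopy stays in $Q$ and meets
$S$ only at $(s,t)=(0,1)$. This crossing is transverse, and its sign
changes with the parity of $m$. Since $\pi_1(Q\setminus S)\cong\Z$ is
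generated by a meridian of $S$, the lemma follows.
\end{proof}

We call an oriented Legendrian link $\Lambda'$ a {\em local modification}
of $\Lambda$ if it is obtained by forming the Legendrian connected sum of
each component with a Legendrian knot in $S^3$ of rotation number $0$.
Recall from~\cite{EH03} that $\rot$ and $\tb+1$ are additive under
connected sum. The double stabilization $S_+S_-$ is an example of a local
modification.

\begin{lemma}\label{lem:exchange}
Let $Z$ be a Weinstein domain, and let $\Lambda\subset\p Z$ be a Legendrian
link which is standard in the sense of Section~\ref{sec:ribbon}. Then
$H(\Lambda')\sim H(\Lambda)$ for every local modification $\Lambda'$ of
$\Lambda$.
\end{lemma}

\begin{proof}
We modify one component $\Lambda_i$ at a time. By (H1) we may first attach
the handles along all other components, whether already modified or not.
Each of them smoothly cancels its own $1$-handle of $Z$. So we obtain a
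Weinstein domain diffeomorphic to $S^1\times B^3$, whose boundary is
$S^1\times S^2$ with its unique tight contact structure~\cite{Eli92}.

In this boundary, $\Lambda_i$ and $\Lambda_i'$ meet a sphere
$\{\mathrm{pt}\}\times S^2$ transversely in one point, with the same sign.
By the light bulb trick both are smoothly isotopic to
$S^1\times\{\mathrm{pt}\}$, and they have the same rotation number.
F.~Ding and H.~Geiges~\cite{DG10} proved that oriented Legendrian knots of
this smooth type in the tight $S^1\times S^2$ are classified up to
Legendrian isotopy by their rotation number (see also~\cite{CDL15}). So
$\Lambda_i$ and $\Lambda'_i$ are Legendrian isotopic, and (H1) applies.
\end{proof}

\subsection{Attaching kinky handles}
Let $\Lambda$ be a Legendrian knot with an arbitrary framing. We call the
integer by which this framing exceeds the Weinstein framing its {\em
defect}. A stabilization raises the defect by one. Hence every framed link
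is isotopic to a Legendrian link all of whose defects are even.

The existence of the Weinstein structure in part (a) of the next
proposition is due to Gompf~\cite{Gom98}. The Whitehead pattern in part
(b) is familiar from the study of Lagrangian concordance~\cite{CNS16}.

\begin{prop}\label{prop:kink}
Let $\Lambda\subset Y$ be an oriented framed Legendrian link. Let $A$ be
the cobordism obtained from $[0,1]\times Y$ by attaching a kinky handle
with $n_i\ge1$ positive kinks along each component $\Lambda_i$.

(a) Suppose that all defects of $\Lambda$ are even and that the $n_i$ are
sufficiently large. Then $A$ has a Weinstein structure for which the tips
form a Legendrian link $\Lambda^+$ with even defects, and
$A\cup H(\Lambda^+)\sim H(\Lambda')$ for a local modification $\Lambda'$ of
$\Lambda$.

(b) Suppose that all defects of $\Lambda$ vanish, and let the $n_i$ be
arbitrary. Then $A$ has a Weinstein structure for which the tips form a
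Legendrian link $\Lambda^+$ with vanishing defects, and
$A\cup H(\Lambda^+)\sim H(\Lambda)$.

In both cases the handles of $A$ are attached in an arbitrarily small
neighborhood of $\Lambda$.
\end{prop}

\begin{proof}
{\bf Step 1. }We give two Legendrian realizations of the model in
Section~\ref{sec:Casson}. Equip $M=S^1\times B^3$ with its standard
Weinstein structure, and take $\tau$ to be a Legendrian knot which crosses
the belt sphere once. The complement $N$ of a standard neighborhood of
$\tau$ is a tight solid torus whose convex boundary has two longitudinal
dividing curves. By~\cite{Hon00} it is a standard neighborhood of a
Legendrian knot $\sigma$. Let $\ell_1$ be the longitude given by the
dividing curves.

By (H2), $M\cup H(\tau)$ is homotopic to the standard ball. In its boundary
$\sigma$ is an unknot. The Seifert longitude $\ell_0$ of $\sigma$ is the
surgery slope, so it meets $\ell_1$ once. Thus $\tb(\sigma)=\pm1$, and
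Bennequin's inequality gives $\tb(\sigma)=-1$. In other words, as a
framing of $\sigma$, $\ell_0$ has one more right-handed twist than
$\ell_1$.

Let $P_1\subset N$ be the usual Legendrian Whitehead double of $\sigma$.
Its front in $J^1(S^1)$ consists of two oppositely oriented parallel
strands, joined by a clasp with two cusps and two positive crossings. It
has smooth type $P_{\ell_1}$, and
$$
 \tb(P_1)=1,\qquad \rot(P_1)=0.
$$
Let $P_0$ be obtained from $P_1$ by letting the two strands of the front
cross twice more. This inserts a right-handed full twist. The new crossings
are negative because the strands have opposite orientations. So $P_0$ has
smooth type $P_{\ell_0}$, and
$$
 \tb(P_0)=-1,\qquad \rot(P_0)=0.
$$
These invariants can be computed on Seifert surfaces in $N$, so they are
unchanged by surgeries outside $N$.

In the first model we use $P_1$ and stabilize $\tau$ once outside $N$. The
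framing $\ell_1$ then gives $\tau$ defect $2$. In the second model we use
$P_0$, and the framing $\ell_0$ gives $\tau$ defect $0$. In the boundary of
$M\cup H(\tau)$, the knot $P_0$ is the untwisted double of an unknot. It is
therefore an unknot with $\tb=-1$, and by~\cite{EF09} it is the standard
Legendrian unknot.

{\bf Step 2. }It suffices to treat one component $\Lambda$, with defect $e$
and $n$ kinks. Join $n$ copies of $M$ to $[0,1]\times Y$ by Weinstein
$1$-handles attached near $\Lambda$. Using these $1$-handles to form
connected sums, set
$$
 \Lambda^\sharp:=
 \begin{cases}
  (S_+S_-)^{\,n-e/2}(\Lambda)\ \#\ nP_1 & \text{in case (a), where }n\ge e/2,\\
  \Lambda\ \#\ nP_0 & \text{in case (b)}.
 \end{cases}
$$
The framing induced on $\Lambda^\sharp$ has defect $e+(2n-e)-2n=0$ in case
(a), and defect $0$ in case (b). So attaching a Weinstein handle along
$\Lambda^\sharp$ produces the smooth cobordism $A$. The tips are the copies
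of $\tau$, and they have the stated defects.

{\bf Step 3. }In $A\cup H(\Lambda^+)$ we may, by (H1), attach the handles
along the tips before the handle along $\Lambda^\sharp$. By (H2), each copy
of $M\cup H(\tau)$ is homotopic to a standard ball, and this ball cancels
against the $1$-handle which joins it to $[0,1]\times Y$. What remains is
$H(\Lambda')$. Here $\Lambda'$ is given by the same formula as
$\Lambda^\sharp$, with $P_1$ or $P_0$ now regarded as a Legendrian knot in
$\p(M\cup H(\tau))=S^3$. By Step 1, $\Lambda'$ is a local modification of
$\Lambda$ in case (a), and it is Legendrian isotopic to $\Lambda$ in case
(b).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Weinstein}]
Put $V_{-1}:=\emptyset$, $A_{-1}:=V_0$ and $C_{-1}:=(B,\fW(|z|^2))$. By (C1)
and Theorem~\ref{thm:CE}(b), condition (C2) also holds for $k=-1$. We
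construct inductively embeddings $f_k:V_k\to\Int B$, each extending the
previous one, with images $D_k$, and $i$-convex Morse functions $\psi_k$ on
$B\setminus\Int D_k$ such that
\begin{itemize}
\item[($*_k$)] $\p D_k$ and $\p B$ are the minimal and maximal regular level
sets of $\psi_k$, the map $f_k:\p V_k\to\p D_k$ is a contactomorphism, and
under this identification $(B\setminus\Int D_k,\fW(\psi_k))\sim C_k$.
\end{itemize}
We start with $D_{-1}=\emptyset$ and $\psi_{-1}=|z|^2$.

Assume ($*_k$). By (C2) we have
$(B\setminus\Int D_k,\fW(\psi_k))\sim A_k\cup C_{k+1}$.
Theorem~\ref{thm:CE}(a) provides an $i$-convex function $\psi$ on
$B\setminus\Int D_k$ and a diffeomorphism
$$
 g:A_k\cup C_{k+1}\to B\setminus\Int D_k,\qquad g|_{\p V_k}=f_k|_{\p V_k},
$$
such that $g^*\fW(\psi)$ is homotopic to the Weinstein structure of
$A_k\cup C_{k+1}$ with fixed function, up to reparametrization. The
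hypersurface $\p V_{k+1}=\p_-C_{k+1}$ is a regular level set throughout this
homotopy, so it carries a path of contact structures. By Gray's theorem we
can make this path constant by composing $g$ with a level preserving
diffeotopy supported near $\p V_{k+1}$.

Extend $f_k$ by $g|_{A_k}$ to $f_{k+1}$, using uniqueness of collars to make
it smooth along $\p V_k$, and let $\psi_{k+1}$ be the restriction of $\psi$
to $g(C_{k+1})$. Restricting the homotopy to $C_{k+1}$ shows ($*_{k+1}$).
Moreover, $D_{k+1}$ is the union of $D_k$ and a regular sublevel set of
$\psi$. So it is a polynomially convex domain by Lemma~\ref{lem:sublevel}.

The $f_k$ together define $f$. Since $D_k\subset\Int D_{k+1}$, the set
$\bigcup_kD_k$ is open, and each of its compact subsets lies, with its hull,
in some $D_k$.
\end{proof}

\begin{remark}\label{rem:single}
The first step of this proof shows that a connected Weinstein domain $V$ is
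diffeomorphic to a polynomially convex domain as soon as $V\cup C\cong B^4$
for some Weinstein cobordism $C$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
(a) By Criterion~\ref{crit:Oka}, $W$ is a regular sublevel set of an
$i$-convex function $\phi$ on a large ball which equals $c|z|^2$ near the
boundary. We may assume that $\phi$ is Morse. The linear path from $c|z|^2$
to $\phi$ consists of $i$-convex functions, and so does a small generic
perturbation of it. No critical point of index $>2$ occurs along this path.
By Cerf theory, the handle decomposition of the ball defined by $\phi$ and a
generic gradient satisfies the hypothesis of Lemma~\ref{lem:cocores}.

Remove from the ball those $2$-handles which do not belong to $W$. The
result is the exterior of their cocores, so it is a ribbon exterior. It is
also a connected manifold obtained from $W$ by attaching handles of index
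$0$ and $1$. Since $\p W$ is connected, it is diffeomorphic to
$W\natural\,k(S^1\times B^3)$ for some $k$.

(b) Let $R$ be a ribbon exterior, and let $V,L,\Gamma$ be as in
Lemma~\ref{lem:ribbon}. Isotope $\Gamma$ in $\p V\setminus L$ to a Legendrian
link $\Lambda_0$ with even defects. The Weinstein domain
$V\cup H(\Lambda_0)$ differs from $R$ only in the framings of its
$2$-handles, so it is homotopy equivalent to $R$. Since $\Lambda_0$ is
standard in $\p(V\cup H(L))$, we have
\begin{equation}\label{eq:ball}
  V\cup H(\Lambda_0)\cup H(L)\cong B^4 .
\end{equation}
So Remark~\ref{rem:single} applies to $V\cup H(\Lambda_0)$.

(c) Keep this notation and set $V_0:=V$. Suppose that we have constructed a
Weinstein domain $V_k$ and a framed Legendrian link
$\Lambda_k\subset\p V_k\setminus L$ with even defects, which is standard in
the boundary of $Z_k:=V_k\cup H(L)$. Apply Proposition~\ref{prop:kink}(a) to
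$\Lambda_k$, away from $L$. This gives a Weinstein cobordism $A_k$ with tips
$\Lambda_{k+1}$, and we set $V_{k+1}:=V_k\cup A_k$.

We claim that $\Lambda_{k+1}$ is standard in $\p Z_{k+1}$. Indeed, $Z_{k+1}$
is obtained from $Z_k\cong\natural\,q(S^1\times B^3)$ by adding one summand
$M$ for each tip, and then $q$ handles of index $2$. Each of these
$2$-handles runs once over its own $1$-handle of $Z_k$ and misses the other
$1$-handles of $Z_k$. The tips miss all $1$-handles of $Z_k$. Cancelling
these $q$ pairs therefore leaves the boundary connected sum of the copies of
$M$, with the tips unchanged. This proves the claim, and the induction
continues.

Set $C_k:=H(L\sqcup\Lambda_k)$. Condition (C1) is~\eqref{eq:ball}. To check
(C2), we attach the handles along $L$ first and work in $\p Z_k$. By (H1),
Proposition~\ref{prop:kink}(a) and Lemma~\ref{lem:exchange},
$$
 A_k\cup C_{k+1}\sim H(L)\cup A_k\cup H(\Lambda_{k+1})
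 \sim H(L)\cup H(\Lambda_k')\sim H(L)\cup H(\Lambda_k)\sim C_k,
$$
where $\Lambda_k'$ is a local modification of $\Lambda_k$. By
Theorem~\ref{thm:Weinstein}, $\bigcup_kV_k$ is diffeomorphic to a bounded
Runge domain. This manifold is the interior of $V$ with Casson handles
attached along the framed link $\Gamma$. By Freedman's theorem it is
homeomorphic to $\Int R$.
\end{proof}

The two remaining proofs start from the same domain.

\begin{lemma}\label{lem:seed}
There are a connected Weinstein domain $V_0$ and a Legendrian knot
$\Lambda_0\subset Y_0:=\p V_0$ such that
\begin{enumerate}
\item $V_0\cup H(\Lambda_0)\cong B^4$ and $H_1(V_0)\cong\Z$;
\item the kernel of $\pi_1(Y_0)\to\pi_1(V_0)$ contains an element of infinite
order;
\item some positive contact structure $\xi'$ on $Y_0$ has a weak symplectic
filling $F$ with $b_2^+(F)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the proof of Theorem~\ref{thm:ribbon}(b) to the exterior of a single
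ribbon disc whose fundamental group is the trefoil group. In this case $L$
is a knot. Let $V_0$ be the Weinstein domain constructed there, and rename
$L$ to $\Lambda_0$. Then (1) follows from~\eqref{eq:ball}.

The manifold $Y_0$ is obtained from $S^3$ by integral surgery on the belt
circle of $H(\Lambda_0)$. As $V_0$ has only handles of index $\le2$, the
group $\pi_1(Y_0)$ maps onto the trefoil group $\pi_1(V_0)$. So
$b_1(Y_0)>0$ and $Y_0\not\cong S^1\times S^2$, which means that $Y_0$ is the
$0$-surgery on a nontrivial knot. By D.~Gabai~\cite{Gab87}, $Y_0$ is
irreducible and carries a coorientable taut foliation. In particular $Y_0$
is aspherical, so $\pi_1(Y_0)$ is torsion free and has nonzero third
homology. The third homology of the trefoil group vanishes. Hence the kernel
in (2) is nontrivial, and (2) follows.

For (3) we argue as P.~Kronheimer and T.~Mrowka do in~\cite{KM04}. By
Eliashberg and W.~Thurston~\cite{ET98} (see~\cite{Bow16,KR17} for foliations
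of low regularity), the taut foliation gives a symplectic form on
$[-1,1]\times Y_0$ for which both boundary components are weakly convex.
Weak convexity is preserved by attaching Weinstein handles~\cite{EH02}.
Attach such a handle to $\{-1\}\times Y_0$ along a Legendrian knot with
$\tb=2$ in a Darboux ball. This creates a surface of self-intersection $+1$.
Closing up this boundary component with a symplectic cap~\cite{Eli04}, we
obtain $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Start with $(V_0,\Lambda_0)$ from Lemma~\ref{lem:seed}, and let
$\beta\in\pi_1(Y_0)$ be an element as in part (2). We construct Weinstein
domains $V_{k+1}=V_k\cup A_k$ and Legendrian knots
$\Lambda_k\subset Y_k:=\p V_k$. With the notation
$G_k:=\pi_1(V_k\setminus\Int V_0)$, so that $G_0=\pi_1(Y_0)$, they will
satisfy
\begin{enumerate}
\item $H(\Lambda_k)\sim A_k\cup H(\Lambda_{k+1})$;
\item $\pi_1(V_{k+1})\cong\Z$, and $\pi_1(V_k)\to\pi_1(V_{k+1})$ is trivial;
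\item $G_k\to G_{k+1}$ is injective.
\end{enumerate}

Suppose that $V_k$ and $\Lambda_k$ have been constructed, and let
$\lambda\in\pi_1(Y_k)$ be freely homotopic to $\Lambda_k$. Since
$V_k\cup H(\Lambda_k)\cong B^4$, the image of $\lambda$ normally generates
$\pi_1(V_k)$ and generates $H_1(V_k)\cong\Z$. The cobordism
$V_k\setminus\Int V_0$ is built on $Y_k$ from handles of index $\ge2$, so
$\pi_1(Y_k)\to G_k$ is onto. Choose $b\in\pi_1(Y_k)$ which maps to
$\beta\in G_0\subset G_k$, and put $a:=\lambda b^{-1}$. Then $b$ is trivial
in $\pi_1(V_k)$. Both $a$ and $b$ have infinite order in $G_k$: the element
$b$ by (3), and the element $a$ because it generates $H_1(V_k)$.

Using (H2), create away from $\Lambda_k$ a $1$-handle and a cancelling
$2$-handle. Call the attaching circle of the latter $\Lambda_{k+1}$. After
the $1$-handle has been attached, the boundary has fundamental group
$\pi_1(Y_k)*\langle z\rangle$, where $z$ is represented by $\Lambda_{k+1}$.
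Since
$$
  azbz^{-1}=\lambda\cdot(b^{-1}zb)\cdot z^{-1},
$$
two applications of Lemma~\ref{lem:slide} turn $\Lambda_k$ into a Legendrian
knot $\Lambda'$ which is disjoint from $\Lambda_{k+1}$ and represents
$azbz^{-1}$. Let $A_k$ consist of the $1$-handle and the $2$-handle along
$\Lambda'$. Then (1) holds by construction. In $\pi_1(V_k)*\langle z\rangle$
the new relation reads $\lambda=1$. So $\pi_1(V_{k+1})=\langle z\rangle$, and
(2) holds. Finally,
$$
  G_{k+1}=\langle G_k,z\mid zbz^{-1}=a^{-1}\rangle
$$
is an HNN extension of $G_k$ along two infinite cyclic subgroups, which
gives (3).

By (1) and Theorem~\ref{thm:Weinstein}, applied with $C_k=H(\Lambda_k)$, the
manifold $U=\bigcup_kV_k$ is diffeomorphic to a bounded Runge domain. It is
simply connected by (2), hence contractible by~\eqref{eq:AN}. By (3), $\beta$
is nontrivial in $\pi_1(U\setminus\Int V_0)=\varinjlim G_k$. So for each $k$
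the loop $b$ in $Y_k$ is not contractible in $U\setminus\Int V_0$. These
loops leave every compact subset of $U$, and therefore $U$ is not simply
connected at infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
The domain will be a slice disc exterior with a Casson handle attached, like
the exotic $\R^4$'s in~\cite{DF92,BG96}. The idea of detecting such
manifolds by means of taut foliations is due to S.~Gadgil~\cite{Gad10}. We
put two different Weinstein structures on the same Casson handle. One shows
that the manifold is a Runge domain, and the other shows that it is exotic.

{\bf Step 1. }Take $V_0,\Lambda_0,\xi'$ and $F$ from Lemma~\ref{lem:seed}.
Let $\xi$ be the contact structure which $V_0$ induces on $Y_0$, and give
$\Lambda_0$ its Weinstein framing with respect to $\xi$. This framed knot is
smoothly isotopic to a $\xi'$-Legendrian knot with even defect. Applying
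Proposition~\ref{prop:kink}(a) repeatedly, we obtain a Casson handle on it,
with stages $A_0,A_1,\dots$ and only positive kinks, such that each
$$
 E_k:=A_0\cup\dots\cup A_{k-1}
$$
is a Weinstein cobordism with negative boundary $(Y_0,\xi')$. Consider the
smooth manifolds $V_k:=V_0\cup E_k$ and $U:=\bigcup_kV_k$. By Freedman's
theorem, $U$ is homeomorphic to the interior of
$V_0\cup H(\Lambda_0)\cong B^4$.

{\bf Step 2. }With respect to $\xi$, the knot $\Lambda_0$ has defect $0$.
Proposition~\ref{prop:kink}(b) allows any positive number of kinks. Applying
it repeatedly, we find a second Weinstein structure on each of the smooth
cobordisms $A_k$, this time starting from $(Y_0,\xi)$. The tips of $A_k$ form
a Legendrian link $\Lambda_{k+1}$ with
$H(\Lambda_k)\sim A_k\cup H(\Lambda_{k+1})$. By Theorem~\ref{thm:Weinstein},
applied with $C_k=H(\Lambda_k)$, the manifold $U$ is diffeomorphic to a
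bounded Runge domain.

{\bf Step 3. }Suppose that $U$ is diffeomorphic to $\R^4$. Then $V_0$ lies in
the interior of a smooth closed ball, and this ball lies in $\Int V_k$ for
some $k$. Its boundary is a smooth $3$-sphere $\Sigma\subset\Int E_k$ which
separates $\p_-E_k$ from $\p_+E_k$.

We now use the Weinstein structure on $E_k$ from Step 1. It makes $F\cup E_k$
a weak symplectic filling of $\p_+E_k$. As in the proof of
Lemma~\ref{lem:seed}, we attach a Weinstein handle along a knot with $\tb=2$
in a Darboux ball, and then a symplectic cap. This gives a closed symplectic
manifold
$$
  F\cup E_k\cup F',\qquad b_2^+(F)>0,\quad b_2^+(F')>0.
$$
The sphere $\Sigma$ splits it as a connected sum of two manifolds with
$b_2^+>0$, so all its Seiberg--Witten invariants
vanish~\cite[Section 2.4]{GS99}. But by C.~Taubes~\cite{Tau94}, a closed
symplectic $4$-manifold with $b_2^+>1$ has a nonzero Seiberg--Witten
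invariant. This contradiction shows that $U$ is not diffeomorphic to $\R^4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT16} T.~Abe and M.~Tange, {\em A construction of slice knots via
annulus twists}, Michigan Math. J. 65 (2016).

\bibitem{AN62} A.~Andreotti and R.~Narasimhan, {\em A topological property of
Runge pairs}, Ann. of Math. 76 (1962).

\bibitem{BG96} \v Z.~Bi\v zaca and R.~Gompf, {\em Elliptic surfaces and some
simple exotic $\R^4$'s}, J. Differential Geom. 43 (1996).

\bibitem{Bow16} J.~Bowden, {\em Approximating $C^0$-foliations by contact
structures}, Geom. Funct. Anal. 26 (2016).

\bibitem{Cha10} B.~Chantraine, {\em Lagrangian concordance of Legendrian
knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem{CDL15} F.~Chen, F.~Ding and Y.~Li, {\em Legendrian torus knots in
$S^1\times S^2$}, J. Knot Theory Ramifications 24 (2015).

\bibitem{CE12} K.~Cieliebak and Y.~Eliashberg, {\em From Stein to Weinstein
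and Back}, AMS Colloquium Publications 59, 2012.

\bibitem{CE15} K.~Cieliebak and Y.~Eliashberg, {\em The topology of rationally
and polynomially convex domains}, Invent. Math. 199 (2015).

\bibitem{CET21} J.~Conway, J.~Etnyre and B.~Tosun, {\em Symplectic fillings,
contact surgeries, and Lagrangian disks}, Int. Math. Res. Not. (2021).

\bibitem{CNS16} C.~Cornwell, L.~Ng and S.~Sivek, {\em Obstructions to
Lagrangian concordance}, Algebr. Geom. Topol. 16 (2016).

\bibitem{DLVW22} A.~Daemi, T.~Lidman, D.~S.~Vela-Vick and C.-M.~M.~Wong,
{\em Ribbon homology cobordisms}, Adv. Math. 408 (2022).

\bibitem{DF92} S.~DeMichelis and M.~Freedman, {\em Uncountably many exotic
$\R^4$'s in standard $4$-space}, J. Differential Geom. 35 (1992).

\bibitem{DG09} F.~Ding and H.~Geiges, {\em Handle moves in contact surgery
diagrams}, J. Topol. 2 (2009).

\bibitem{DG10} F.~Ding and H.~Geiges, {\em The diffeotopy group of
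$S^1\times S^2$ via contact topology}, Compos. Math. 146 (2010).

\bibitem{Eli92} Y.~Eliashberg, {\em Contact $3$-manifolds twenty years since
J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem{Eli04} Y.~Eliashberg, {\em A few remarks about symplectic filling},
Geom. Topol. 8 (2004).

\bibitem{EF09} Y.~Eliashberg and M.~Fraser, {\em Topologically trivial
Legendrian knots}, J. Symplectic Geom. 7 (2009).

\bibitem{ET98} Y.~Eliashberg and W.~Thurston, {\em Confoliations}, AMS
University Lecture Series 13, 1998.

\bibitem{EH02} J.~Etnyre and K.~Honda, {\em Tight contact structures with no
symplectic fillings}, Invent. Math. 148 (2002).

\bibitem{EH03} J.~Etnyre and K.~Honda, {\em On connected sums and Legendrian
knots}, Adv. Math. 179 (2003).

\bibitem{Fre82} M.~Freedman, {\em The topology of four-dimensional manifolds},
J. Differential Geom. 17 (1982).

\bibitem{Gab87} D.~Gabai, {\em Foliations and the topology of $3$-manifolds
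III}, J. Differential Geom. 26 (1987).

\bibitem{Gad10} S.~Gadgil, {\em Open manifolds, Ozsv\'ath--Szab\'o invariants
and exotic $\R^4$'s}, Expo. Math. 28 (2010).

\bibitem{Gom98} R.~Gompf, {\em Handlebody construction of Stein surfaces},
Ann. of Math. 148 (1998).

\bibitem{Gom05} R.~Gompf, {\em Stein surfaces as open subsets of $\C^2$},
J. Symplectic Geom. 3 (2005).

\bibitem{Gom13} R.~Gompf, {\em Smooth embeddings with Stein surface images},
J. Topol. 6 (2013).

\bibitem{Gom20} R.~Gompf, {\em Creating Stein surfaces by topological
isotopy}, arXiv:2002.02042.

\bibitem{GS99} R.~Gompf and A.~Stipsicz, {\em $4$-Manifolds and Kirby
Calculus}, AMS Graduate Studies in Mathematics 20, 1999.

\bibitem{Hon00} K.~Honda, {\em On the classification of tight contact
structures I}, Geom. Topol. 4 (2000).

\bibitem{How85} J.~Howie, {\em On the asphericity of ribbon disc complements},
Trans. Amer. Math. Soc. 289 (1985).

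\bibitem{KR17} W.~Kazez and R.~Roberts, {\em $C^0$ approximations of
foliations}, Geom. Topol. 21 (2017).

\bibitem{KM04} P.~Kronheimer and T.~Mrowka, {\em Witten's conjecture and
Property P}, Geom. Topol. 8 (2004).

\bibitem{NRS26} S.~Nemirovski, J.~Reppekus and N.~Shcherbina, {\em Hulls and
boundaries}, arXiv:2605.25800.

\bibitem{NS16} S.~Nemirovski and K.~Siegel, {\em Rationally convex domains and
singular Lagrangian surfaces in $\C^2$}, Invent. Math. 203 (2016).

\bibitem{Ser55} J.-P.~Serre, {\em Une propri\'et\'e topologique des domaines
de Runge}, Proc. Amer. Math. Soc. 6 (1955).

\bibitem{Sta62} J.~Stallings, {\em The piecewise-linear structure of Euclidean
space}, Proc. Cambridge Philos. Soc. 58 (1962).

\bibitem{Sto07} E.~L.~Stout, {\em Polynomial Convexity}, Progress in
Mathematics 261, Birkh\"auser, 2007.

\bibitem{Tau94} C.~Taubes, {\em The Seiberg--Witten invariants and symplectic
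forms}, Math. Res. Lett. 1 (1994).

\end{thebibliography}

\end{document}
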